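\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\FG}[1]{\F[\![#1]\!]}
\newcommand{\up}[1]{{\uparrow}_{#1}^{\G_2}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
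\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator*{\colim}{colim}

\title[Finite resolutions of the $K(n)$-local sphere]{The duality resolution of the $K(2)$-local sphere at $p=2$, and finite resolutions at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a duality resolution of the whole $K(2)$-local sphere at the prime $2$. The duality resolution of Beaudry--Bobkova--Henn resolves only the fixed points of the norm one subgroup $\G_2^1$. Our method applies at every height and every prime. It shows that $L_{K(n)}S^0$ has a resolution of length $n^2$ by finite wedges of homotopy fixed points of Morava $E$-theory with respect to finite groups, and that it has no shorter one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a height $n\geq 1$. Let $E=E_n$ be Morava $E$-theory over $\F=\F_{p^n}$, for a formal group law which is defined over $\F_p$ and has all its automorphisms defined over $\F$. When $n=p=2$, we use the formal group law of the curve $y^2+y=x^3$. We write $\G_n=\Sn_n\rtimes\Gal$ for the Morava stabilizer group, where $\Gal=\Gal(\F/\F_p)$, so that $L_{K(n)}S^0\simeq E^{h\G_n}$.

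A finite resolution (Definition~\ref{def:res}) assembles a spectrum such as $E^{h\G_n}$ in finitely many steps from the spectra $E^{hF}$ with $F$ finite. At $n=p=2$, Beaudry, Bobkova and Henn \cite{BBH}, extending \cite{Bea} and \cite{BG}, constructed the duality resolution
\begin{equation}\label{eq:half}
E^{h\G_2^1}\to E^{hG_{48}}\to E^{hG_{12}}\to E^{hG_{12}}\to \Sigma^{48}E^{hG_{48}}
\end{equation}
for the norm one subgroup $\G_2^1$. They point out that, unlike its analogue at $p=3$ \cite{GHMR}, it cannot be doubled to resolve the sphere. The sphere does have Henn's centralizer resolution \cite{HennCent}, but that is not a duality resolution. Our first result gives one. The finite groups in it are described in Section~\ref{sec:group}.

\begin{theorem}\label{thm:top}
Let $n=p=2$, and let $Y$ be the cofiber of the restriction $E^{hG_8}\to E^{hG_4}$. There is a resolution of spectra
\begin{multline*}
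L_{K(2)}S^0\to E^{hG_{48}}\to E^{hG_{12}}\vee E^{hG_{12}}\to E^{hG_{12}}\vee Y\vee E^{hG_{12}}\\
\to E^{hG_{12}}\vee E^{hG_{12}}\to \Sigma^{48}E^{hG_{48}}.
\end{multline*}
It induces an exact sequence of Morava modules.
\end{theorem}

This is not a double of \eqref{eq:half}: the group $G_{48}$ occurs only at the two ends, and there is one new spectrum in the middle. The algebraic counterpart is as follows. Here $\W=W(\F)$, the arrows ${\uparrow}$ denote Galois-twisted induction, and $\lambda$ is the sign character of $G_8/G_4$.

\begin{theorem}\label{thm:alg}
There is an exact sequence of complete Galois-twisted $\G_2$-modules
\begin{multline*}
0\to \W\up{G_{48}}\to (\W\up{G_{12}})^{2}\to (\W\up{G_{12}})^{2}\oplus \W(\lambda)\up{G_8}\\
\to (\W\up{G_{12}})^{2}\to \W\up{G_{48}}\to\W\to 0 .
\end{multline*}
\end{theorem}

Among resolutions of this shape, this one is as small as possible (Remark~\ref{rem:minimal}).

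Beyond height two, Henn \cite{HennRes} constructed finite resolutions of the sphere when $p-1$ does not divide $n$, and when $n=p-1$. To our knowledge the other cases were open, including all $n\geq 3$ at $p=2$. We settle all of them, for every closed subgroup and with the optimal length.

\begin{theorem}\label{thm:all}
Let $n$ and $p$ be arbitrary, and let $H\subseteq\G_n$ be a closed subgroup of dimension $d$.
\begin{enumerate}
\item[(a)] There is a resolution $E^{hH}\to X_0\to\dots\to X_d$ which induces an exact sequence of Morava modules. For $s<d$, the spectrum $X_s$ is a finite wedge of spectra $E^{hP}$, with $P$ a finite $p$-subgroup of $H\cap\Sn_n$. The spectrum $X_d$ is a retract of such a wedge.
\item[(b)] If $H$ maps onto $\Z_p$, then $X_d$ can also be taken to be such a wedge.
\item[(c)] There is no resolution of $E^{hH}$ of length less than $d$ whose terms are retracts of finite wedges of spectra $\Sigma^tE^{hF}$ with $F\subseteq \G_n$ finite.
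\end{enumerate}
In particular, $L_{K(n)}S^0$ has a resolution of length $n^2$ by finite wedges of spectra $E^{hP}$, and it has no shorter one.
\end{theorem}

The constructions cited above start from an exact sequence of modules and then realize it, using computations of $\pi_*E^{hF}$. We instead build the resolution in a category of genuine equivariant pro-spectra, before $E$ enters. There the orbits have connective mapping spectra, so the obstructions vanish. What has to be proved is that the construction stops, and this follows from Smith theory. The only computation with $E^{hF}$ that we need is the known Spanier--Whitehead dual of $E^{hG_{24}}$ \cite{Bob,BGHS}, which accounts for the suspension $\Sigma^{48}$.

Several ingredients have precedents. Finite complexes of permutation modules for profinite groups were studied in general by Symonds \cite{Sym}, and for $\G_n$ by Henn \cite{HennRes}. Equivariant pro-spectra for profinite groups go back to Fausk \cite{Fausk}. Our category is a profinite relative of the proper equivariant stable category of \cite{DHLPS}. The length in Theorem~\ref{thm:all} is the analogue of the theorem of Mart\'inez-P\'erez and Nucinkis \cite{MPN} that the Mackey dimension of a virtually torsion-free discrete group is its virtual cohomological dimension.

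\begin{rem}
In contrast to \cite{BBH}, we give no formulas for the maps. The terms in Theorem~\ref{thm:top} are arranged symmetrically, but we do not prove that the tower is equivalent to its Spanier--Whitehead dual.
\end{rem}

\subsection*{Organization of the paper}
Section~\ref{sec:background} sets up the equivariant category and its functor to $K(n)$-local spectra. Section~\ref{sec:all} proves Theorem~\ref{thm:all}. Section~\ref{sec:alg} constructs the duality resolution equivariantly and deduces Theorem~\ref{thm:alg}. Section~\ref{sec:top} proves Theorem~\ref{thm:top}.

\section{Background}\label{sec:background}

\subsection{Resolutions and homotopy fixed points}

\begin{defn}[{\cite[3.3.1]{HennRes}}]\label{def:res}
A sequence $X\to X_0\to\dots\to X_d$ is a \emph{resolution of length $d$} if it is spliced from cofiber sequences $Z_s\to X_s\to Z_{s+1}$, $0\le s\le d$, with $Z_0=X$ and $Z_{d+1}\simeq *$.
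\end{defn}

We write $E_*X=\pi_*L_{K(n)}(E\wedge X)$. Devinatz and Hopkins \cite{DH} construct $K(n)$-local commutative ring spectra $E^{hH}$ for closed $H\subseteq \G_n$, functorial in the finite orbits $\G_n/H$, with the following properties. (See \cite[\S1]{BG} for formal group laws other than Honda's.)
\begin{itemize}
\item $E^{hH}$ is the $K(n)$-local colimit of the $E^{hH'}$ over the open $H'\supseteq H$.
\item If $H'$ is open and normal in $H$, then $E^{hH}\simeq (E^{hH'})^{h(H/H')}$. For finite $H$ we get the usual homotopy fixed points.
\item $E_*E^{hH}$ is the module of continuous functions $\G_n/H\to E_*$.
\item For a finite spectrum $Z$, the $K(n)$-local $E$-based Adams spectral sequence of $E^{hH}\wedge Z$ converges strongly and has $E_2$-term $H^*(H;E_*Z)$.
\end{itemize}

\subsection{Groups and twisted group rings}
Let $G$ be $\G_n$ or, if $p=2$, either $\G_n$ or $P\G_n=\G_n/\{\pm1\}$. We write $\widetilde H\subseteq\G_n$ for the preimage of $H\subseteq G$. Let $G^0$ be the kernel of $G\to\Gal$, and let $\cF$ be the set of finite $p$-subgroups of $G^0$. Fix open normal subgroups $U=U_1\supset U_2\supset\cdots$ of $G$ with trivial intersection, where $U\subseteq G^0$ is pro-$p$ and torsion-free.

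For $P\in\cF$, put
\[W_P=N_G(P)/P,\qquad U_P=U\cap N_G(P).\]
Then $U_P$ embeds in $W_P$ as an open normal subgroup. Let $\Lambda_P$ be the Galois-twisted completed group ring of $W_P$ over $\F$, in which $gw=g(w)g$ for $w\in \F$.

We use three standard facts about compact $p$-adic analytic groups. They have finitely many conjugacy classes of finite $p$-subgroups \cite[Theorem 4.23]{DDMS}. Their completed group rings are Noetherian. A torsion-free analytic pro-$p$ group of dimension $d$ is a Poincar\'e duality group of dimension $d$. For the last two, see \cite{Laz,SW}.

\subsection{Equivariant pro-spectra}
Let $R$ be the finite \'etale extension of the $p$-complete sphere $S^0_p$ with $\pi_0R=\W$. The group $\Gal$ acts on $R$, and $R\simeq \Gal_+\wedge S^0_p$ by the normal basis theorem. There is a $\Gal$-equivariant map of commutative rings $R\to E^{h\Sn_n}$ \cite[\S5.4]{Rog}. We view $R$ as a cofree commutative algebra in genuine $\Gal$-spectra, and inflate it to the groups $G/U_i$.

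Let $\cC_i$ be the $\infty$-category of compact $R$-modules in genuine $G/U_i$-spectra. The equivariant homotopy groups of its objects are finitely generated $\Z_p$-modules. Let $\cC$ be the colimit of the $\cC_i$ along inflation. We work in the stable $\infty$-category $\Pro(\cC)$. It has all products, so idempotents split in its homotopy category.

For $H\subseteq G$ closed, $F\subseteq G$ finite, and $A$ a finite $F$-spectrum, define
\[R[G/H]=\{R\wedge (G/U_iH)_+\}_i,\qquad \ind_FA=\{R\wedge (G/U_i)_+\wedge_FA\}_i .\]
For a pro-object $X=\{X_\alpha\}$, let $\res_FX$ be the limit, in genuine $F$-spectra, of the pullbacks of the $X_\alpha$ to $F$. Then
\begin{equation}\label{eq:adj}
[\ind_FA,X]\cong[A,\res_FX]^F\cong\lim_\alpha\,[A,X_\alpha]^F.
\end{equation}
Indeed, $F$ embeds in $G/U_i$. So, for fixed $\alpha$ and large $i$, the spectrum of maps from the $i$th term of $\ind_FA$ to $X_\alpha$ in $\cC_i$ is the spectrum of $F$-maps $A\to X_\alpha$, independently of $i$. The groups $[A,X_\alpha]^F$ are compact, so there are no higher limits. In particular, \eqref{eq:adj} is a pro-$p$ group.

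Let $\cT$ be the thick subcategory of the homotopy category of $\Pro(\cC)$ generated by the $R[G/H]$. It contains $R=R[G/G]$ and all the $\ind_FA$.

\subsection{The homology of fixed points}
Geometric fixed points commute with inflation. For $P\in\cF$ we may therefore define
\[\cH^P_*X=\lim_\alpha H_*(\Phi^PX_\alpha;\F_p).\]
This is a homological functor with values in profinite $\Lambda_P$-modules. For example,
\[\cH_*^PR[G/H]=\FG{(G/H)^P},\]
concentrated in degree $0$. In particular, $\cH^P_*R[G/P]=\Lambda_P$.

\begin{lemma}\label{lem:limits}
Let $X\in\cT$, let $Q\in\cF$, and let $P$ be normal in $Q$.
\begin{enumerate}
\item[(a)] The $Q$-spectrum $\res_QX$ is bounded below.
\item[(b)] The natural map $H_*(\Phi^P\res_QX;\F_p)\to\cH^P_*X$ is an isomorphism.
\item[(c)] The groups $\pi_m^{Q/P}(H\underline{\F}_p\wedge\Phi^P\res_QX)$ vanish for large $m$. Here $\underline{\F}_p$ is the constant Mackey functor.
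\end{enumerate}
\end{lemma}
\begin{proof}
Each statement defines a thick subcategory, so we may take $X=R[G/H]$. Then $\res_QX$ is the limit of a tower $R\wedge (Y_i)_+$, with $Y_i$ finite $Q$-sets. It is connective, since $\lim^1$ vanishes.

Smashing with a connective spectrum of finite type commutes with limits of towers of connective spectra. This applies to $H\F_p$, to $H\underline\F_p$, and to the universal space which defines $\Phi^P$. This proves (b). It also identifies the groups in (c) with $\lim_i\pi_m^{Q/P}(H\underline\F_p\wedge R\wedge (Y_i^P)_+)$, which is zero for $m\neq0$.
\end{proof}

\begin{lemma}\label{lem:hur}
Let $X\in\cT$ and $P\in\cF$, and let $\rho$ be a virtual real representation of $P$. Suppose that $\cH^Q_mX=0$ whenever $Q\subseteq P$ and $m<\dim\rho^Q$. Then $[\ind_PS^\rho,\Sigma^mX]=0$ for $m>0$, and the Hurewicz map
\[[\ind_PS^\rho,X]\to\cH^P_{\dim\rho^P}X\]
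is onto.
\end{lemma}
\begin{proof}
The $P$-spectrum $Z=S^{-\rho}\wedge\res_PX$ is bounded below and its homotopy groups are pro-$p$. If $Z\neq0$, choose $m$ minimal, and then $Q$ minimal, with $\pi^Q_mZ\neq0$. In the bottom degree, $\pi_m\Phi^QZ$ is $\pi_m^QZ$ modulo transfers from proper subgroups. Hence $H_m(\Phi^QZ;\F_p)=(\pi_m^QZ)/p\neq0$, and $m\geq0$ by Lemma~\ref{lem:limits}(b). So $Z$ is connective. It follows that both maps $\pi_0^PZ\to\pi_0\Phi^PZ\to H_0(\Phi^PZ;\F_p)$ are onto.
\end{proof}

\begin{defn}
An object $X\in\cT$ is \emph{acyclic} if $\cH_*^PX=0$ for all $P\in\cF$. Let $\cD$ be the Verdier quotient of $\cT$ by the acyclic objects.

A \emph{cell} is an object $R[G/P]$ with $P\in\cF$. An object of $\cD$ is \emph{projective} if it is a retract of a finite sum of cells. It is \emph{flat} if, for every $P\in\cF$, the module $\cH^P_*X$ is concentrated in degree $0$ and finitely generated over $\Lambda_P$. In that case we write $\cH^PX=\cH_0^PX$.
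\end{defn}

A map in $\cD$ is an isomorphism if and only if it is one on every $\cH^P_*$. By Lemma~\ref{lem:hur} there are no nonzero maps from a cell to an acyclic object. So maps out of cells are the same in $\cT$ and in $\cD$. The same lemma gives
\begin{equation}\label{eq:orth}
[D,\Sigma M]=0\qquad\text{for $D$ projective and $M$ flat.}
\end{equation}
If $D$ is projective, then $\cH^PD$ is free of finite rank over the local ring $\FG{U_P}$. This is because $U_P$ acts freely on $(G/Q)^P$ for $Q\in \cF$, with finitely many orbits (see the proof of Theorem~\ref{thm:all}(a)). In particular, projective objects are flat.

\begin{lemma}\label{lem:idem}
Let $D$ be projective and $f\colon D\to D$. There is an idempotent $e$ of the form $fg$ such that $\cH^P(e)=\cH^P(f)$ for every $P$ for which $\cH^P(f)$ is idempotent.
\end{lemma}
\begin{proof}
Give $[D,D]=\lim_\alpha[D,D_\alpha]$ the profinite topology of \eqref{eq:adj}. The kernels $J$ of the maps to $[D,D_\alpha]/p^m$ are open right ideals and form a basis at $0$. Postcomposition with a fixed map is continuous. So the annihilator of each finite module $[D,D]/J$ is an open two-sided ideal contained in $J$. Thus $[D,D]$ is a profinite ring.

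Its action on each element of $\cH^PD$ is continuous, because that element lifts to a map $R[G/P]\to D$. Now take $e=\lim_m f^{m!}$ and $g=\lim_m f^{m!-1}$.
\end{proof}

\subsection{Passage to $K(n)$-local spectra}
Let $\ov E$ be the $E$-module $E/(p,u_1,\dots,u_{n-1})$, a form of Morava $K$-theory.

\begin{prop}\label{prop:E}
There is an exact contravariant functor $\cE$ from $\cD$ to the $K(n)$-local homotopy category with
\[\cE(R[G/H])\simeq E^{h\widetilde H},\qquad \cE(\ind_FA)\simeq\map(A,E)^{h\widetilde F}.\]
If $\cH_*^1X$ is concentrated in degree $0$, then there is a natural isomorphism $\ov E_*\cE(X)\cong\Hom^c_\F(\cH^1_0X,\ov E_*)$.
\end{prop}
\begin{proof}
For $X\in\cC_i$, put $\cE(X)=\map_R(X,E^{h\widetilde U_i})^{h(G/U_i)}$. This is compatible with inflation, because $E^{h\widetilde U_i}\simeq (E^{h\widetilde U_{i+1}})^{h(U_i/U_{i+1})}$. Extend $\cE$ to $\Pro(\cC)$ by $K(n)$-local filtered colimits. The first formula is then the colimit description of $E^{h\widetilde H}$. For the second, there is a natural map $\cE(\ind_FA)\to\map(A,E)^{h\widetilde F}$. It is an equivalence for orbits, hence for all finite $A$.

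For $X\in\cC$, the natural map $E\wedge\cE(X)\to\map_R(X,E)$ is a $K(n)$-equivalence, since it is one for orbits. So for a pro-object $X$,
\[\ov E\wedge\cE(X)\simeq\colim_\alpha\map_R(X_\alpha,\ov E).\]
Filter $\ov E$ by its Postnikov tower. This gives a spectral sequence
\[\Hom_\F^c(\cH^1_sX,\ov E_t)\Longrightarrow\ov E_{t-s}\cE(X).\]
It converges for $X\in\cT$. Indeed, the functor $M\mapsto\colim_\alpha\map_R(X_\alpha,M)$ changes connectivity and coconnectivity by a bounded amount, since this is a thick condition which holds for $R[G/H]$. The last claim follows. It also follows that $\cE$ kills acyclic objects, and so descends to $\cD$.
\end{proof}

Suppose now that we have triangles in $\cD$
\begin{equation}\label{eq:triangles}
M_{s+1}\to D_s\to M_s,\qquad 0\le s\le d,\qquad M_{d+1}=0.
\end{equation}
Applying $\cE$ gives a resolution $\cE(M_0)\to\cE(D_0)\to\dots\to\cE(D_d)$. If $\cH^1_*$ of every term in \eqref{eq:triangles} is concentrated in degree $0$, then all these spectra have even Morava $K$-theory. Their Morava modules are then even \cite[Proposition 8.4]{HS}, and so the resolution is exact on Morava modules.

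\section{Finite resolutions at all heights}\label{sec:all}

\subsection{Summary of results}
The main step is a criterion which says that projectivity can be tested on the torsion-free groups $U_P$.

\begin{theorem}\label{thm:crit}
Let $X\in\cD$ be flat. If $\cH^PX$ is projective over $\FG{U_P}$ for every $P\in\cF$, then $X$ is projective.
\end{theorem}

We prove this after four lemmas, and then deduce Theorem~\ref{thm:all}.

\subsection{The projectivity criterion}
A \emph{cover} of a flat object $X$ is a map $D\to X$ from a projective object which is onto on every $\cH^P$.

\begin{lemma}\label{lem:cover}
Every flat $X$ has a cover by a finite sum of cells $R[G/P]$, using only groups $P$ with $\cH^PX\neq0$. The fiber of any cover is flat.
\end{lemma}
\begin{proof}
For each of the finitely many conjugacy classes of $P$, choose finitely many generators of $\cH^PX$. Realize them by maps $R[G/P]\to X$, using Lemma~\ref{lem:hur}. The fiber of a cover $D\to X$ has homology $\ker(\cH^PD\to\cH^PX)$ in degree $0$. This is finitely generated because $\Lambda_P$ is Noetherian.
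\end{proof}

\begin{lemma}\label{lem:transfer}
If $D$ is projective, then every $\Lambda_P$-linear map $\cH^PD\to\Lambda_P$ is induced by a map $D\to R[G/P]$.
\end{lemma}
\begin{proof}
We may take $D=R[G/Q]$. The set $(G/Q)^P$ is a finite union of $W_P$-orbits, and it suffices to realize a map which is supported on one orbit. After conjugating $Q$, we may assume that $P\subseteq Q$ and that this is the orbit of $eQ$. Its stabilizer is $A=N_Q(P)/P$. The image of $eQ$ is $A$-invariant in $\Lambda_P$, so it has the form $\bigl(\sum_{a\in A}a\bigr)x$.

Induce the transfer $S^0\to (Q/P)_+$ up from $Q$ to get a map $R[G/Q]\to R[G/P]$. On $\cH^P$ it sends a point of $(G/Q)^P$ to the sum of its preimages in $(G/P)^P=W_P$. So it sends $eQ$ to $\sum_{a\in A} a$ and vanishes on the other orbits. Now compose with an endomorphism of $R[G/P]$ which induces right multiplication by $x$. One exists by Lemma~\ref{lem:hur}.
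\end{proof}

The next lemma uses Serre's tensor induction argument, in the profinite form of \cite{Sym}. Recall that a representation of a finite $p$-group in characteristic $p$ is free as soon as one of its higher cohomology groups vanishes \cite[IX, \S4]{Serre}.

\begin{lemma}\label{lem:serre}
Let $S$ be an analytic pro-$p$ group with an open normal torsion-free subgroup $S'$. Let $M$ be a profinite $\FG S$-module which is projective over $S'$ and over every finite subgroup of $S$. Then $M$ is projective.
\end{lemma}
\begin{proof}
Choose a finite resolution of $\F_p$ by finitely generated free $\F_p[\![S']\!]$-modules. Its tensor induction to $S$ is a finite resolution of $\F_p$ by modules $\F_p[\![Y_m]\!]$, where each $Y_m$ is a profinite $S$-set on which $S'$ acts freely. (For odd $p$ the Koszul signs can be absorbed into the basis, since a pro-$p$ group has no sign characters.) The stabilizers of $Y_m$ are finite.

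Let $M^\vee$ be the Pontryagin dual of $M$. It has a finite right resolution by the modules of continuous functions $\map^c(Y_m,M^\vee)$. Consider a class of positive degree in $H^*(S;\map^c(Y_m,M^\vee))$. By Shapiro's lemma it vanishes on each orbit in $Y_m$. By continuity it vanishes on an invariant clopen neighborhood of each orbit. Finitely many such sets can be refined to a partition of $Y_m$, so the class is zero.

Therefore $H^q(S;M^\vee)=0$ for large $q$. Since $M$ is projective over $S'$, we have $H^q(S;M^\vee)=H^q(S/S';(M^\vee)^{S'})$ for all $q$. So $(M^\vee)^{S'}$ is free over $S/S'$. Thus $H^1(S;M^\vee)=0$, and $M$ is projective.
\end{proof}

\begin{lemma}\label{lem:smith}
Let $X$ be flat, and suppose that $\cH^QX=0$ for all $Q\in\cF$ which properly contain $P$. If $M=\cH^PX$ is projective over $\FG{U_P}$, then it is projective over $\Lambda_P$.
\end{lemma}
\begin{proof}
Let $S$ be a Sylow pro-$p$ subgroup of the kernel of $W_P\to\Gal$. Let $A=Q/P$ be a finite subgroup of $S$, so that $Q\in\cF$. Consider the genuine $A$-spectrum $Z=\Phi^P\res_QX$.

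By Lemma~\ref{lem:limits}, its geometric fixed points for nontrivial subgroups are bounded below and have zero mod $p$ homology. So they vanish mod $p$. Hence $EA_+\wedge Z\to Z$ becomes an equivalence after smashing with $H\underline\F_p=H\underline\Z/p$. This gives
\[H_*(A;M)\cong H_*(Z_{hA};\F_p)\cong\pi_*^A(H\underline\F_p\wedge Z),\]
which vanishes in large degrees by Lemma~\ref{lem:limits}(c). So $M$ is projective over $A$. By Lemma~\ref{lem:serre} it is projective over $\FG S$.

Finally, there is a $w\in\F$ with $\sum_{g\in W_P/S}g(w)=1$, because field traces are onto and $S$ has index prime to $p$ in the kernel. So the identity of $M$ is a transfer from $S$, and $M$ is a retract of $\Lambda_P\otimes_{\FG S}M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Choose a cover $q\colon D\to X$ which minimizes the sum, over conjugacy classes of $P$, of the ranks of $\cH^PD$ over $\FG{U_P}$. Let $X'$ be its fiber. We show that $X'=0$.

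If not, choose $P$ maximal with $M=\cH^PX'\neq0$. By hypothesis, the inclusion $M\subseteq\cH^PD$ has an $\FG{U_P}$-linear retraction $r$. So $M$ is projective over $\FG{U_P}$, and hence over $\Lambda_P$ by Lemma~\ref{lem:smith}.

The identity of $\Lambda_P$ equals $\sum_{g\in W_P/U_P}g\theta g^{-1}$, where $\theta$ is the projection onto $\FG{U_P}$. Since $M$ is a summand of some $\Lambda_P^m$, its identity has the same form for some $\FG{U_P}$-linear $\theta$. Then $\sum_g g\theta rg^{-1}$ is a $\Lambda_P$-linear retraction $\cH^PD\to M$. Factor it as
\[\cH^PD\to\Lambda_P^m\to M.\]
By Lemmas~\ref{lem:transfer} and~\ref{lem:hur}, these two maps are induced by maps in $\cD$. We obtain an endomorphism
\[f\colon D\to R[G/P]^{\oplus m}\to X'\to D\]
such that $qf=0$ and $\cH^P(f)$ is an idempotent with image $M$.

Lemma~\ref{lem:idem} gives an idempotent $e=fg$ with $\cH^P(e)\neq0$. Since $qe=0$, the restriction of $q$ to the image of $1-e$ is still a cover. It has smaller total rank, which is a contradiction.
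\end{proof}

\subsection{The construction of the resolutions}
In the rest of this section $G=\G_n$.

\begin{proof}[Proof of Theorem~\ref{thm:all}(a)]
Let $M_0=R[G/H]$. The map $gH\mapsto g^{-1}Pg$ embeds the set of $N_G(P)$-orbits of $(G/H)^P$ in the finite set of conjugacy classes of finite $p$-subgroups of $H$. So $\cH^PM_0$ is a finite sum of modules $\FG{U_P/(U_P\cap gHg^{-1})}$. It follows that $M_0$ is flat, and that $\cH^PM_0$ has projective dimension at most $d$ over $\FG{U_P}$. Moreover, $\cH^PM_0=0$ unless $P$ is conjugate to a subgroup of $H$.

For $0\leq s<d$, choose inductively a cover $D_s\to M_s$ as in Lemma~\ref{lem:cover}, with fiber $M_{s+1}$. Only cells $R[G/P]$ with $P\subseteq H$ are needed. The module $\cH^PM_d$ is a $d$th syzygy of $\cH^PM_0$, so it is projective over $\FG{U_P}$. By Theorem~\ref{thm:crit}, $M_d$ is projective. By \eqref{eq:orth} its covers split, so it too is a retract of a sum of cells with $P\subseteq H$. Set $D_d=M_d$ and apply $\cE$ to the triangles \eqref{eq:triangles}.
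\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}(b)]
Let $\mathcal P$ be the additive category of retracts of finite sums of cells $R[G/P]$ with $P\subseteq H$. Suppose that a flat object $M_0$ admits triangles \eqref{eq:triangles} with all $M_s$ flat and all $D_s\in\mathcal P$. Put
\[\chi(M_0)=\sum_s(-1)^s[D_s]\in K_0(\mathcal P).\]
By \eqref{eq:orth}, Schanuel's lemma and the horseshoe lemma hold for covers, with their usual proofs. So $\chi$ is well defined, and it is additive on triangles of such objects.

Let $H'$ be the kernel of a surjection $H\to\Z_p$, and let $\gamma\in H$ map to a generator. Every finite subgroup of $H$ lies in $H'$. Hence $(G/H')^P\to(G/H)^P$ is a principal $\Z_p$-bundle for each $P$. Checking on $\cH^P$, we get a triangle
\[R[G/H']\xrightarrow{\gamma-1}R[G/H']\to R[G/H]\]
in $\cD$. The proof of (a) applies to $H'$ as well, so $\chi(R[G/H])=0$.

Thus $[D_d]$ is an integer combination of classes of cells. This means that there is a finite sum of cells $A\in\mathcal P$ such that $D_d\oplus A$ is a finite sum of cells in $\mathcal P$. Since $d\geq1$, we may add $A$ to both $D_d$ and $D_{d-1}$, with the identity map between the two copies.
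\end{proof}

Note that (b) applies to $\G_n$, which maps onto $\Z_p$ by the reduced determinant.

\subsection{The lower bound}
The passage to the limit along transfers in the next proof is modeled on the computation of the dual of $E$ in \cite{Str}. Smash products here are $K(n)$-local.

\begin{proof}[Proof of Theorem~\ref{thm:all}(c)]
Let $Z$ be a finite spectrum of type $n$, and put $H_i=H\cap U_i$. The Adams spectral sequence of $E^{hH_i}\wedge Z$ has $E_2$-term $H^s(H_i;E_tZ)$. These groups are finite and vanish for $s>d$. The transfers $E^{hH_{i+1}}\to E^{hH_i}$ induce corestriction on $E_2$-terms.

Poincar\'e duality turns corestriction on $H^s$ into the map induced by inclusion on $H_{d-s}$. Hence $\lim_iH^s(H_i;E_tZ)$ is zero for $s\neq d$, and is isomorphic to $E_tZ$ for $s=d$. Limits of finite groups are exact, so the limit of the $E_\infty$-terms is nonzero in filtration $d$. Therefore, for some $i$, the group $\pi_*(E^{hH_i}\wedge Z)$ has a nonzero element of Adams filtration $d$.

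For any closed $L\subseteq G$, multiplication gives an equivalence
\[E^{hU_i}\wedge E^{hL}\simeq\prod_{g\in U_i\backslash G/L}E^{h(U_i\cap gLg^{-1})},\]
as one checks on Morava modules. So $E^{hH_i}$ is a retract of $E^{hU_i}\wedge E^{hH}$. Also, for finite $F$, the spectrum $E^{hU_i}\wedge E^{hF}$ is a finite product of copies of $E$.

A resolution of length $m$ as in (c) therefore builds $E^{hU_i}\wedge E^{hH}\wedge Z$ from $m+1$ layers, each a retract of an $E$-module. Let $I$ be the fiber of $L_{K(n)}S^0\to E$. The map $I\wedge X\to X$ is null when $X$ is such a layer. By induction, $I^{\wedge(m+1)}\wedge X\to X$ is null when $X$ is built from $m+1$ layers. So every element of Adams filtration greater than $m$ is zero, and $m\geq d$.
\end{proof}

\section{Algebraic duality resolution}\label{sec:alg}

From now on $n=p=2$ and $G=P\G_2$. We construct triangles \eqref{eq:triangles} with $M_0=R$. To get a small resolution we use, besides cells, two objects induced from representation spheres.

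\subsection{The group and its finite subgroups}\label{sec:group}
We follow the notation of \cite[\S2]{BBH}. The group $\Sn_2$ is the unit group of the maximal order $\mathcal O$ of the quaternion division algebra $\mathbb D$ over $\mathbb Q_2$, and $\G_2=\mathbb D^\times/\langle-2\rangle$. Let $i,j,k\in\mathcal O$ be the standard quaternions. Put $\omega=-\frac12(1+i+j+k)$, and let $\sigma\in\G_2$ be the class of $j-k$. The element $\sigma$ has order $2$, maps to the generator of $\Gal$, and conjugates $i$ to $-i$. We set
\begin{gather*}
G_{24}=\langle i,\omega\rangle,\qquad G_{48}=\langle i,\omega,\sigma\rangle,\qquad G_{12}=\langle-\omega,\sigma\rangle,\\
G_8=\langle i,\sigma\rangle,\qquad G_4=\langle-1,\sigma\rangle .
\end{gather*}
Thus $G_8$ is dihedral and $G_4\cong C_2\times\Gal$. A prefix $P$ denotes the image in $G$. We abbreviate
\[F=PG_{48}\cong\mathfrak S_4,\qquad V=P\langle i,j\rangle\cong C_2\times C_2,\qquad C=P\langle i\rangle\cong C_2 .\]

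Let $K$ be the image of $1+2\mathcal O$ in $G$; this is the group $PK$ of \cite{BBH}. We use the following facts from \cite[\S2.5]{Bea} and \cite[\S2.5]{BBH}.
\begin{enumerate}
\item[(K1)] $G=K\rtimes F$, and $K$ is a pro-$2$ Poincar\'e duality group of dimension $4$.
\item[(K2)] $K=K^1\rtimes\Z_2$, where $K^1$ is normal in $G$ and $\Z_2$ is generated by $\pi=1+2\omega$.
\item[(K3)] The coinvariants $H_1(K;\F)_V$ are two-dimensional, spanned by the classes of two elements $\alpha$ and $\alpha\pi$ of $\Z_2[\omega]^\times$. In particular, $\omega$ acts trivially on them.
\end{enumerate}
We take $U=K$. For $Q\subseteq V$, let $K_Q$ be the centralizer of $Q$ in $K$. By (K1), $U_Q=K_Q$ and $(G/F)^Q=K_Q$.

\begin{lemma}\label{lem:centralizers}
Every group in $\cF$ is conjugate in $G$ to $1$, $C$ or $V$. The group $K_V\cong\Z_2$ is central in $G$. The group $K_C\cong\Z_2^2$ has a basis whose two elements are interchanged by $j$.
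\end{lemma}
\begin{proof}
A group in $\cF$ embeds in $V$. Its preimage in $\Sn_2$ has a unique involution, so it is $C_2$, $C_4$ or $Q_8$. The first claim now follows from the Skolem--Noether theorem.

The elements of $\Sn_2$ which commute up to sign with both $i$ and $j$ form the group $\Z_2^\times\langle i,j\rangle$. So $K_V=1+4\Z_2$. The elements which commute up to sign with $i$ form the group
\[\Z_2[i]^\times\langle j\rangle=\bigl(1+(1+i)^3\Z_2[i]\bigr)\rtimes\langle i,j\rangle.\]
So $K_C=1+(1+i)^3\Z_2[i]$. The logarithm identifies this group with $(1+i)^3\Z_2[i]$, which has the basis $2+2i$, $2-2i$.
\end{proof}

Let $\Lambda=\Lambda_1$ and $S=K\rtimes V$, so that $G=S\rtimes PG_{12}$. The twisted group ring of $PG_{12}\cong\mathfrak S_3$ over $\F$ is semisimple. It has three simple modules, each of dimension one over $\F$, on which $\omega$ acts by the three characters $1,\psi,\psi^2$. Inducing them to $G$ gives the indecomposable projective $\Lambda$-modules $\Pi_0,\Pi_1,\Pi_2$. Each is free of rank one over $\FG S$, and $\Pi_0=\FG{G/PG_{12}}$. The radical of a $\Lambda$-module $N$ is $I(S)N$, where $I$ denotes the augmentation ideal.

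By Lemmas~\ref{lem:hur} and~\ref{lem:idem}, each finitely generated projective $\Lambda$-module $\Pi$ is $\cH^1$ of a retract $R(\Pi)$ of a finite sum of copies of $R[G/1]$. If $\cH^1_*X$ vanishes in negative degrees, then every map $\Pi\to\cH^1_0X$ is induced by a map $R(\Pi)\to X$. In particular,
\[R(\Pi_0)\cong R[G/PG_{12}],\]
since $\cH_*^C$ and $\cH_*^V$ vanish on both sides.

\begin{lemma}\label{lem:invariant}
Let $F'\subseteq G$ be finite, and suppose that $F'\cap G^0$ has a normal Sylow $2$-subgroup $P$. Let $\rho$ be a virtual representation of $F'$ such that $X$, $P$ and $\rho$ satisfy the hypothesis of Lemma~\ref{lem:hur}. Then every $F'$-invariant $x\in\cH^P_{\dim\rho^P}X$ is the image of the fundamental class under some map $\ind_{F'}S^\rho\to X$.
\end{lemma}
\begin{proof}
Choose $w\in\F$ with $\sum_{g\in F'/P}g(w)=1$. Lift $wx$ to $[S^\rho,\res_{F'}X]^P$ and transfer the lift to $F'$. The result has Hurewicz image $\sum_{g\in F'/P}g(wx)=x$.
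\end{proof}

\subsection{The construction of the resolution}
Regard $\lambda$ as a real representation of $PG_8$, and let $B=\ind_{PG_8}S^{\lambda-1}$. There is a triangle
\begin{equation}\label{eq:B}
B\to R[G/PG_4]\to R[G/PG_8].
\end{equation}
It shows that $\cH_*^1B\cong\FG{G/PG_8}$, in degree $0$, and that $\cH_*^VB=0$. It also shows that $\cH_*^CB=\FG{N_G(C)/PG_8}$, in degree $-1$. This last module is free of rank one over $\FG{K_C\rtimes\langle j\rangle}$.

We now define maps $D_s\to M_s$ for $0\le s\le3$, and let $M_{s+1}$ be their fibers. Each map will be onto on $\cH_0^1$, so that $\cH^1_*M_s$ stays concentrated in degree $0$.

\emph{Step 0.} Let $D_0=R[G/F]$, with the projection to $M_0=R$. Then $\cH^Q_*M_1=I(K_Q)$, in degree $0$, for $Q=1,C,V$.

\emph{Step 1.} The quotient of $I(K)$ by its radical is $H_1(K;\F)_V$. By (K3), the projective cover of $I(K)$ is $\Pi_0^2$. Let $D_1=R(\Pi_0^2)\to M_1$ realize it. For $Q=C,V$, we get $\cH_*^QM_2=I(K_Q)$, in degree $-1$.

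\emph{Step 2.} By Lemma~\ref{lem:centralizers}, the coinvariants of $I(K_C)$ under the pro-$2$ group $K_C\rtimes\langle j\rangle$ are one-dimensional. Since $\sigma$ acts semilinearly, they are spanned by the image of a $\sigma$-invariant element $x\in I(K_C)$. By Nakayama's lemma, $x$ generates $I(K_C)$.

Lemma~\ref{lem:invariant} gives a map $B\to M_2$ which hits $x$, and so is onto on $\cH^C_{-1}$. Let $J$ be the kernel on $\cH^C_{-1}$. It is a second syzygy of $\F$ over the power series ring $\FG{K_C}$ in two variables. So $J$ is free over $\FG{K_C}$, of rank $2-1=1$.

Let $\Pi'$ be the projective cover of the cokernel of $\cH_0^1B\to\cH^1_0M_2$. Lift it to a map $\Pi'\to\cH_0^1M_2$, and let $D_2=B\oplus R(\Pi')\to M_2$ be the resulting map.

\emph{Step 3.} Let $\Pi''$ be the projective cover of $\cH_0^1M_3$, and let $D_3=R(\Pi'')\to M_3$ realize it.

The homology at the nontrivial subgroups is then as follows.
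\[
\begin{array}{c|cccc}
 & M_1&M_2&M_3&M_4\\ \hline
\cH^C_* & I(K_C)&\Sigma^{-1}I(K_C)&\Sigma^{-1}J&\Sigma^{-2}J\\
\cH^V_* & I(K_V)&\Sigma^{-1}I(K_V)&\Sigma^{-2}I(K_V)&\Sigma^{-3}I(K_V)
\end{array}
\]
Put $N_s=\cH^1_0D_s$ for $s\le3$, and $N_4=\cH_0^1M_4$. We have an exact sequence of $\Lambda$-modules
\begin{equation}\label{eq:N}
0\to N_4\to N_3\to N_2\to N_1\to N_0\to\F\to0 .
\end{equation}
The modules $N_0,\dots,N_3$ are free of finite rank over $\FG K$. By (K1), so is $N_4$.

\subsection{The last term}
Let $\rho$ be the representation of $F=G/K$ by conjugation on the pure real quaternions. This is the rotation representation of the cube. The dimensions of $\rho$, $\rho^C$ and $\rho^V$ are $3$, $1$ and $0$. Smashing with $S^\rho$ is an autoequivalence of $\cD$, which shifts the module $\cH^Q_*$ by $\dim\rho^Q$. Put
\[T=S^{\rho-3}\wedge R[G/F]\cong\ind_FS^{\rho-3}.\]

\begin{lemma}\label{lem:split}
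There is an isomorphism $M_4\cong T\oplus R(\Pi''')$ for a projective $\Lambda$-module $\Pi'''$.
\end{lemma}
\begin{proof}
By the table, $M=S^{3-\rho}\wedge M_4$ is flat and each $\cH^QM$ is free over $\FG{K_Q}$. By Theorem~\ref{thm:crit}, $M$ is projective.

Let $z$ be a generator of the central subgroup $K_V$. Then $\cH^VM=I(K_V)$ is freely generated over $\FG{K_V}$ by the $F$-invariant element $z-1$. Lemma~\ref{lem:invariant} gives a map $f\colon R[G/F]\to M$ which is an isomorphism on $\cH^V$.

The $\Lambda_V$-module $\cH^VR[G/F]$ is projective, since it is induced from the semisimple twisted group ring of $F/V$. So the projection $R[G/V]\to R[G/F]$ is split on $\cH^V$. Together with Lemma~\ref{lem:transfer}, this gives a map $g\colon M\to R[G/V]\to R[G/F]$ with $\cH^V(gf)$ the identity.

We claim that $gf$ is an isomorphism. The composite
\[R[G/V]\to R[G/F]\xrightarrow{gf}R[G/F]\to R\]
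is an element of $\pi_0^VR$, which is the Burnside ring of $V$ tensored with $\W$. Its number of $Q$-fixed points, reduced modulo $2$, is the augmentation of $\cH^Q(gf)(1)\in\FG{K_Q}$. Since $V$ is a $2$-group, this residue does not depend on $Q\subseteq V$. It is $1$ for $Q=V$. So $\cH^Q(gf)(1)$ is a unit for every $Q$, which proves the claim.

Thus $M\cong R[G/F]\oplus Z$, where $Z$ is flat and $\cH^VZ=0$. Also $\cH^CZ=0$, because $\cH^CM=J$ and $\cH^CR[G/F]$ both have rank one over $\FG{K_C}$. By Lemma~\ref{lem:smith}, $\Pi'''=\cH^1Z$ is projective over $\Lambda$. A map $R(\Pi''')\to S^{\rho-3}\wedge Z$ realizing the identity of $\Pi'''$ is then an isomorphism.
\end{proof}

So $N_4=\FG{G/F}\oplus\Pi'''$. Write $\ov N=\F\otimes_{\FG K}N$ for a $\Lambda$-module $N$. The complex $\ov N_\bullet$ computes $H_*(K;\F)$, with its action of $PG_{24}$ by conjugation.

\begin{lemma}\label{lem:fundamental}
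The projection $\ov N_4\to\ov{\FG{G/F}}=\F$ maps the line $H_4(K;\F)\subseteq\ov N_4$ isomorphically onto $\F$.
\end{lemma}
\begin{proof}
Restrict to $S$, and put $L=\FG{G/F}=\FG{S/V}$. Let $N'_\bullet\subseteq N_\bullet$ be the subcomplex obtained by replacing $N_4$ with $\Pi'''$. In the derived category of profinite $\FG S$-modules there is a triangle
\[N'_\bullet\to\F\xrightarrow{c}\Sigma^4L .\]
We first show that $c\in H^4(S;L)$ is nonzero.

Let $a\in H^3(V;\F_2)$ be the product of the three nonzero classes of degree one. Put $\ell(-)=H^*(V;-)[a^{-1}]$. This functor takes values in $K_V$-modules, and $\ell(\F)\neq0$. The class $a$ restricts to zero on every proper subgroup of $V$. So, for a profinite $V$-set $X$,
\[\ell(\FG X)=\FG{X^V}\otimes_\F\ell(\F).\]
Thus $\ell$ vanishes on $\Pi'''$, $N_3$, $N_2$ and $N_1$, and
\[\ell(N'_\bullet)=\ell(N_0)=\FG{K_V}\otimes_\F\ell(\F).\]
This module has no nonzero $K_V$-invariants. If $c$ were zero, it would contain the trivial module $\ell(\F)$ as a retract. So $c\neq0$.

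As a $K$-module $L=\FG K$, so $H^*(K;L)$ is concentrated in degree $4$. As in the identification of the last term in \cite{Bea,BBH}, the Lyndon--Hochschild--Serre spectral sequence shows that $H^4(S;L)\to H^4(K;L)$ is injective. By Poincar\'e duality, the augmentation induces an isomorphism $H^4(K;L)\to H^4(K;\F)$. So the image of $c$ in $H^4(K;\F)$ is nonzero. This image is represented by the projection $\ov N_4\to\F$, which is therefore nonzero on $H_4(K;\F)$.
\end{proof}

\subsection{The multiplicities}

\begin{prop}\label{prop:mult}
We have $\Pi'''=0$ and $\Pi'\cong\Pi''\cong\Pi_0^2$.
\end{prop}
\begin{proof}
Let $\nu=\sum_{v\in V}v$. It annihilates $I(V)N$ for every $\F[V]$-module $N$. If $N$ is free, then $\nu N=N^V$.

Since $N_3$ is a projective cover, the image of $\ov N_4$ lies in $I(V)\ov N_3$. So $\nu\ov{\Pi'''}$ consists of cycles, that is, it lies in $H_4(K;\F)$. By Lemma~\ref{lem:fundamental} it is zero. Since $\ov{\Pi'''}$ is free over $\F[V]$, we get $\Pi'''=0$. Hence $\ov N_4=H_4(K;\F)$ and
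\[H_3(K;\F)=\ker(\ov N_3\to\ov N_2).\]

Next, $\ov N_2=\F[F/PG_8]\oplus\ov{\Pi'}$. The element $\nu$ annihilates the first summand, because every point of $F/PG_8$ has a nontrivial stabilizer in $V$. By the choice of $\Pi'$, the image of $\ov N_3$ in the second summand lies in $I(V)\ov{\Pi'}$. So $\nu\ov N_3$ consists of cycles, and
\[(\ov N_3)^V=H_3(K;\F)^V\cong H^1(K;\F)^V .\]
The last isomorphism is Poincar\'e duality. It is equivariant, because the generator of $H_4(K;\F_2)=\F_2$ is invariant. By (K3), this space is two-dimensional with trivial action of $\omega$. On the other hand, $(\ov\Pi_m)^V$ is the character $\psi^m$. Therefore $\Pi''\cong\Pi_0^2$.

Finally, we take Euler characteristics in the representation ring of $\langle\omega\rangle$. By (K2), $H_*(K;\F)$ is built from the kernel and the cokernel of $\pi-1$ on $H_*(K^1;\F)$, in adjacent degrees. Since $\pi$ commutes with $\omega$, its Euler characteristic is zero.

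Put $r=1+\psi+\psi^2$. Then $[\ov\Pi_m]=r+\psi^m$ and $[\F[F/PG_8]]=2r$. Hence
\[0=1-2(r+1)+\bigl(2r+[\ov{\Pi'}]\bigr)-2(r+1)+1,\]
which gives $[\ov{\Pi'}]=2(r+1)$. The three classes $r+\psi^m$ are linearly independent, so $\Pi'\cong\Pi_0^2$.
\end{proof}

We have now constructed triangles \eqref{eq:triangles} with $d=4$, $M_0=R$, and
\begin{equation}\label{eq:D}
\begin{gathered}
D_0=R[G/F],\qquad D_1=D_3=R[G/PG_{12}]^{\oplus2},\\
D_2=B\oplus R[G/PG_{12}]^{\oplus2},\qquad D_4=T.
\end{gathered}
\end{equation}
For all of their terms, $\cH^1_*$ is concentrated in degree $0$.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Consider the homological functor $X\mapsto\lim_\alpha H_*(X_\alpha;\Z)$, with values in profinite Galois-twisted $G$-modules. By the Bockstein sequence and Nakayama's lemma, it vanishes in every degree in which $\cH^1_*X$ does. So it is defined on $\cD$, and it turns our triangles into short exact sequences.

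Its value on $R[G/H]$ is $\W[\![G/H]\!]$. Its value on $B$ is $\W(\lambda)\up{G_8}$, by \eqref{eq:B}. Its value on $T$ is $\W\up{G_{48}}$, since $\rho$ is orientable. Splice the short exact sequences and inflate them to $\G_2$.
\end{proof}

\begin{rem}\label{rem:minimal}
The ranks over $K$ of the terms in Theorem~\ref{thm:alg} are $1,8,14,8,1$. They cannot be lowered. Consider any exact sequence \eqref{eq:N} of finitely generated $\Lambda$-modules, free over $\FG K$ of ranks $r_s$, with $N_0\cong N_4\cong\FG{G/F}$ and with $N_1$, $N_3$ projective. The first and last differentials of $\ov N_\bullet$ vanish. So $\ov N_1$ maps onto $H_1(K;\F)$, and $\ov N_3$ contains $H_3(K;\F)$. By (K3), $r_1$ and $r_3$ are multiples of $4$ which are at least $8$. Then $r_2=r_1+r_3-2\geq14$. Since $r_2\equiv2\bmod 4$, the module $N_2$ is never projective. So some new term such as $Y$ is needed in the middle.
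\end{rem}

\section{Topological duality resolution}\label{sec:top}

It remains to identify $\cE(T)=(S^{3-\rho}\wedge E)^{hG_{48}}$. Write $D(-)$ for $K(2)$-local Spanier--Whitehead duality. We use three results of Beaudry, Goerss, Hopkins and Stojanoska, all stated in the introduction of \cite{BGHS}. Let $F'$ be a subgroup of $G_{48}$.
\begin{enumerate}
\item There is a $2$-complete sphere $I_{\G}$ with an action of $\G_2$ such that $DE\simeq\map(I_\G,E)$ equivariantly. Moreover, $D(E^{hF'})\simeq(DE)^{hF'}$.
\item Suppose that $F'$ has an elementary abelian Sylow $2$-subgroup modulo the center of $\G_2$. Let $L$ be an $F'$-stable $\Z$-lattice in the Lie algebra which spans it over $\mathbb Q_2$ and has rank $4$. Then $I_\G$ is $F'$-equivalent to the $2$-completion of $S^{\mathbb R\otimes L}$ \cite[Theorem 8.11, Propositions 9.8 and 9.14]{BGHS}.
\item $D(E^{hF'})\simeq\Sigma^{44}E^{hF'}$. For $F'=G_{48}$ this is due to Bobkova \cite{Bob}.
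\end{enumerate}

\begin{prop}\label{prop:48}
There is an equivalence $(S^{3-\rho}\wedge E)^{hG_{48}}\simeq\Sigma^{48}E^{hG_{48}}$.
\end{prop}
\begin{proof}
Put $A=S^{3-\rho}\wedge E$. Apply (1)--(3) to $F'=G_{24}$, with $L$ a multiple of $\Z\{1,i,j,k\}$. Then $\mathbb R\otimes L=1+\rho$, and we obtain an equivalence
\[\Sigma^{48}E^{hG_{24}}\simeq A^{hG_{24}}.\]
The unit of $E^{hG_{24}}$ gives a class $y\in\pi_{48}A^{hG_{24}}$ with nonzero Hurewicz image in $\ov E$-homology.

By Proposition~\ref{prop:E} for the group $\G_2$, the map $A^{hG_{24}}\to A$ is injective on $\ov E$-homology. So the image of $y$ in $\pi_{48}A\cong E_{48}$ has nonzero Hurewicz image. The maximal ideal of $E_0$ is invariant, so its multiples have zero Hurewicz image. Therefore $y$ maps to a generator of the $E_0$-module $\pi_{48}A$.

The spectrum $A^{hG_{24}}$ is an $R$-module with a compatible action of $G_{48}/G_{24}=\Gal$. By Galois descent,
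\[\pi_*A^{hG_{24}}\cong\W\otimes_{\Z_2}\pi_*A^{hG_{48}}.\]
Thus $y$ is a $\W$-linear combination of classes in $\pi_{48}A^{hG_{48}}$. Since $E_0$ is local, one of these classes also maps to a generator. It defines a $G_{48}$-equivariant map of $E$-modules $\Sigma^{48}E\to A$ which is an underlying equivalence. Now take homotopy fixed points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Apply $\cE$ to the triangles with terms \eqref{eq:D}. As explained after Proposition~\ref{prop:E}, the result is a resolution of $\cE(R)=L_{K(2)}S^0$ which is exact on Morava modules. That proposition gives $\cE(R[G/F])\simeq E^{hG_{48}}$ and $\cE(R[G/PG_{12}])\simeq E^{hG_{12}}$. The triangle \eqref{eq:B} gives $\cE(B)\simeq Y$. Finally, Proposition~\ref{prop:48} gives $\cE(T)\simeq\Sigma^{48}E^{hG_{48}}$.
\end{proof}

\end{document}
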